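\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{times}

\DeclareMathOperator*{\E}{\mathbb{E}}
\let\Pr\relax
\DeclareMathOperator*{\Pr}{\mathbb{P}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\law}{law}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\KL}[2]{D\left(#1\,\middle\|\,#2\right)}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{The Price of Confidence for Heavy Hitters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many measurements are needed to find heavy hitters when the failure probability $\delta$ is far below $1/n$? For $\ell_2$, Li, Nakos and Woodruff showed that independent repetition is optimal. For $\ell_1$, they left a polynomial gap between their lower bound $\Omega(\epsilon^{-1}\sqrt{\log(1/\delta)})$ and the $\Oh(\epsilon^{-1}\log(n/\delta))$ counters of \textsc{Count-Min}. We prove the following matching bounds, valid when they are at most $n^{0.99}$.
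\begin{enumerate}
\item ($\ell_1$ Heavy Hitters) The optimal number of measurements is
\[
\Theta\Big(\epsilon^{-1}\sqrt{\log n\cdot\log(n/\delta)}\Big)
\]
whenever this quantity is at most $\epsilon^{-2}$. So \textsc{Count-Min} is suboptimal for $\delta=n^{-\omega(1)}$, by up to a polynomial factor. The lower bound holds even for non-negative vectors.
\item (All Norms and All Failure Probabilities) For $\ell_p$ with $0<p\le2$, the corresponding answer is $\Theta(\epsilon^{-1}\log^{1-p/2}n\cdot\log^{p/2}(n/\delta))$. When $\epsilon$ is polynomially small in $n$, we determine the complexity of the $\ell_\infty/\ell_p$ problem for every $\delta$, including $\delta=0$.
\item (Bits and Widths) Multiplied by $\log n$, the same bounds give the optimal number of bits for arbitrary turnstile algorithms on streams of unrestricted length. The case $\delta=0$ gives the order of the Gelfand widths of the $\ell_p$ ball in $\ell_\infty$, for $p<1$ and polynomially related dimensions.
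\end{enumerate}
The lower bounds come from one theorem on additive maps into abelian groups. It turns the failure of a sketch to locate small coordinates in a typical input into a failure to locate a large coordinate in a rare input.
\end{abstract}

\section{Introduction}

A linear sketch stores $\Phi x$ in place of a vector $x\in\R^n$, and can be maintained under insertions and deletions. One of its basic uses is to find the large coordinates of $x$. \textsc{Count-Min} \cite{CM} does this for the $\ell_1$ norm and \textsc{Count-Sketch} \cite{CCF} for the $\ell_2$ norm. Both repeat a hash table of size $\Oh(1/\epsilon)$ independently $\Oh(\log(n/\delta))$ times. For $\delta\ge1/\poly(n)$ this is optimal \cite{DIPW,JST}.

Much smaller failure probabilities are needed when one sketch has to serve a very large family of vectors. At the far end of this range lie the deterministic sketches, which for $\ell_1$ use $\epsilon^{-2}$ measurements up to logarithmic factors \cite{Ganguly,NNW}. The question is how the cost moves from $\epsilon^{-1}$ to $\epsilon^{-2}$ as $\delta$ decreases.

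Li, Nakos and Woodruff \cite{LNW} took up this question, and theirs is the work closest to ours. They proved that \textsc{Count-Sketch} uses the optimal number of measurements for $\ell_2$. For $\ell_1$ they proved a lower bound of $\Omega(\epsilon^{-1}\sqrt{\log(1/\delta)})$ for signed vectors when $\log(1/\delta)\lesssim\epsilon^{-2}$, and left its optimality open. At $\delta=2^{-1/\epsilon}$, for example, the answer was known only to lie between about $\epsilon^{-3/2}$ and $\epsilon^{-2}$.

We show that neither the known upper bound nor the known lower bound is the truth. The optimum is the geometric mean of the cost of \textsc{Count-Min} and the cost at constant failure probability.

\subsection{Problem Formulation}

We write $x_{-s}$ for $x$ with its $s$ largest coordinates in magnitude set to zero. Throughout, $p\in(0,2]$ and $\gamma\in(0,1)$ are fixed, and hidden constants may depend on them. Logarithms and entropies are natural.

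\begin{definition}[Heavy hitters]
A coordinate $i$ is \emph{$\epsilon$-heavy} if $|x_i|^p\ge\epsilon\|x\|_p^p$. We use the following guarantees, numbered as in \cite{LNW}.
\begin{itemize}
\item[1.] Output a list that contains every $\epsilon$-heavy coordinate and only $(\epsilon/2)$-heavy coordinates.
\item[2.] ($\ell_\infty/\ell_p$) Output $\hat x$ with $\|x-\hat x\|_\infty^p\le\epsilon\|x_{-\lceil1/\epsilon\rceil}\|_p^p$.
\item[$2'$.] Output $\hat x$ with $\|x-\hat x\|_\infty^p\le\epsilon\|x\|_p^p$.
\end{itemize}
\end{definition}

In \cite{LNW}, Guarantee 2 is phrased as a list of $\Oh(1/\epsilon)$ coordinates with estimates. That form follows from ours after rescaling $\epsilon$, and it implies Guarantee $2'$.

A \emph{scheme with $m$ measurements} is a random matrix $\Phi\in\R^{m\times n}$ with a measurable decoder. For each fixed $x$, the decoder must meet the guarantee from $\Phi$ and $\Phi x$ with probability at least $1-\delta$. In the strict turnstile model only vectors $x\ge0$ occur.

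A \emph{turnstile algorithm with $b$ bits} has a read-only random string, which is not charged. For each value of the string it is an automaton with at most $2^b$ states that reads updates $\pm e_i$. It must succeed with probability $1-\delta$ on each stream whose final vector has entries bounded by $n^{C}$, where $C=C(p)$ is a large constant. The length of the stream and its intermediate vectors are unrestricted, as in \cite{LNgW}.

\subsection{Our Results}

\noindent\textbf{The $\ell_1$ problem.}
Table~\ref{tab} compares our bound with earlier ones. Suppose that $n^{-0.49}\le\epsilon\le n^{-\gamma}$. Then for every $\delta\in[0,1/3]$ the optimal number of measurements under Guarantee 2 is
\[
\Theta\left(\min\left\{\epsilon^{-1}\sqrt{\log n\cdot\log(n/\delta)},\ \epsilon^{-2}\right\}\right).
\]
Randomness therefore keeps helping until $\log(1/\delta)\approx\epsilon^{-2}/\log n$. By contrast, \textsc{Count-Min} already reaches the deterministic cost at $\log(1/\delta)\approx\epsilon^{-1}$. For larger $n$, the first expression remains tight whenever it is the smaller of the two. In the strict turnstile model it can be attained, under Guarantee 1, with query time $\epsilon^{-1}\poly\log(n/\delta)$.

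\begin{table}[h]
\centering
\begin{tabular}{|c|c|c|}
\hline
Paper & Measurements & Remark\\
\hline
\cite{CM} & $\Oh(\epsilon^{-1}\log(n/\delta))$ & \\
\cite{NNW} & $\Oh(\epsilon^{-2}\log n)$ & $\delta=0$; $\Oh(\epsilon^{-2})$ if $\epsilon\le n^{-\gamma}$\\
\cite{DIPW,JST} & $\Omega(\epsilon^{-1}\log n)$ & \\
\cite{LNW} & $\Omega(\epsilon^{-1}\sqrt{\log(1/\delta)})$ & up to $\epsilon^{-2}$; signed vectors\\
\hline
This paper & $\Oh(\epsilon^{-1}\sqrt{\log n\log(n/\delta)})$ & \\
This paper & $\Omega(\epsilon^{-1}\sqrt{\log n\log(n/\delta)})$ & up to $\epsilon^{-2}$; non-negative vectors\\
\hline
\end{tabular}
\caption{Bounds for $\ell_1$ heavy hitters. Lower bounds are stated for values below $n^{0.99}$.}\label{tab}
\end{table}

\noindent\textbf{Other norms.}
For $\ell_p$ the exponent of $\log(1/\delta)$ is $p/2$. Thus $p=2$ is the only value in $(0,2]$ for which repetition is the optimal way to gain confidence. For polynomially small $\epsilon$ and extremely small $\delta$, a second regime appears, in which Reed--Solomon matrices give the optimum. We determine that regime too.

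\medskip\noindent\textbf{Bits.}
The bounds of \cite{LNW} concern real measurements of Gaussian inputs. Our argument is discrete, so it also bounds the memory of arbitrary turnstile algorithms. In particular, the $\Oh(\epsilon^{-1}\log(n/\delta)\log n)$ bits of \textsc{Count-Sketch} are optimal for $\ell_2$.

\medskip\noindent\textbf{Widths.}
Deterministic $\ell_\infty/\ell_p$ estimation is governed by the Gelfand widths of the $\ell_p$ ball in $\ell_\infty$. For $p<1$, the widths in $\ell_q$ are known up to constants when $q\le2$ \cite{FPRU}. For $q=\infty$, the estimates we know of \cite{Vybiral,FPRU} leave a power of $\log n$ undetermined. We find this power when the dimensions are polynomially related.

\medskip\noindent\textbf{What remains open.}
Our bounds do not match when $n$ is superpolynomial in $1/\epsilon$ and $\delta$ lies in the second regime. For $p=1$ that regime is $\log n\log(n/\delta)>\epsilon^{-2}$, and the gap there is at most a factor $\Oh(\log n)$. Its endpoint $\delta=0$ is a classical open problem: the best bounds are $\Omega(\epsilon^{-2}\log n/\log(1/\epsilon))$, from Alon's rank bound \cite{Alon}, and $\Oh(\epsilon^{-2}\log n)$. We do not improve these.

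\section{Our Techniques}

\subsection{Upper bounds}
The algorithms are simple. With $m$ measurements we first remove the largest $s\approx m/\log n$ coordinates, which is many more than the $1/\epsilon$ we are asked to report. This step fails with probability only $e^{-\Omega(m)}$. For $p=1$ it leaves a residual of Euclidean norm $\Oh(\|x\|_1/\sqrt s)$. A second sketch estimates each coordinate of the residual to within $\sqrt{\log(n/\delta)/m}$ times that norm. Each of the two factors gains $\sqrt m$, while repetition improves only the second.

Correcting a sparse estimate by a linear estimate of its residual is a known idea. It appears for deterministic sketches in \cite{NNW}, and as debiasing in statistics \cite{ZZ}. What we add is the choice of $s$ as a function of $\delta$.

\subsection{Lower bounds}
The argument of \cite{LNW} hides a spike in Gaussian noise with a known support. Such noise must have more than $m$ coordinates, since otherwise the sketch measures all of them. Our algorithm shows that the hardest noise has only about $m/\log n$ large coordinates, at unknown positions. The sketch of this noise need not resemble a Gaussian. Moreover, we must understand events of probability $\delta$, about which the usual entropy bounds say nothing. We proceed in three steps.

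\emph{One collision.} Let $W$ be a sum of $s$ random unit items. On average the sketch carries only $\lambda\approx m/s$ nats about one item. If $\lambda\ll\log n$, there are items $j\ne j'$ and noise vectors $W,W'$ such that $e_j+W$ and $e_{j'}+W'$ have the same sketch. Given $j$ and $j'$, the laws of $W$ and $W'$ are within relative entropy $\lambda$ of uniform. To get $m/s$ in place of $(m\log n)/s$, we use geometrically weighted levels as in \cite{DIPW}.

\emph{Repair.} To make $j$ heavy, we want to use this collision $t$ times. Using $t$ fresh copies of the noise gains nothing, because the noise then grows as fast as the spike. We reuse the noise instead. By exchanging about a $1/t$ fraction of its items, we turn $W'$ into a new sample from the law of $W$. The items put in are within relative entropy $\Oh(t\lambda)$ of uniformly random items, and so are the items taken out.

This is an entropic form of reverse hypercontractivity on product spaces \cite{MOS,Kamath}. We prove it by a sequential coupling in the style of Marton \cite{Marton}, because we also need to control how often each item is exchanged.

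\emph{Chaining.} Alternating collisions and repairs gives two vectors with the same sketch:
\[
te_j+(\text{first noise})+(\text{items put in})
\quad\text{and}\quad
te_{j'}+(\text{last noise})+(\text{items taken out}).
\]
Both are non-negative and have $\Oh(s)$ items. Each is within relative entropy $\Oh(t^2\lambda)$ of a distribution that does not depend on the sketch. Hence $\log(1/\delta)=\Oh(t^2\lambda)$. Setting $t\approx\epsilon s$ and $\lambda\approx\log n$ gives the bound for $\ell_1$.

\section{Formal Statement of Results}

Let $\delta\in[0,1/3]$, and put $k=1/\epsilon$, $L=\log n$ and $\Delta=\log(n/\delta)$, with $\Delta=\infty$ if $\delta=0$. Define
\[
M=k\,L^{1-p/2}\Delta^{p/2},
\qquad
M^*=\begin{cases}
k^{\frac2{2-p}}\,L^{\frac{2-2p}{2-p}}, & 0<p\le1,\\[2pt]
k^{2/p}\min\{\Delta,n\}^{2-2/p}, & 1\le p\le2.
\end{cases}
\]
For $p=1$ these are $k\sqrt{L\Delta}$ and $k^2$. Direct calculation gives the following relations. If $p<2$ and $M\le M^*$, then $\Delta L\le M$. If $\Delta L\le M$ and $\Delta\le n$, then $M\le M^*$. For $p\le1$,
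\begin{equation}\label{eq:star}
k^{2/p}(M^*/L)^{2-2/p}=M^*.
\end{equation}

\subsection{Upper Bounds}

\begin{theorem}[First regime]\label{thm:up1}
Guarantee 2 can be met with $\Oh(M+\Delta)$ measurements.
\end{theorem}

For $p=1$ the term $\Delta$ can be dropped. It exceeds $M$ only if $M>k^2L$, and then the deterministic scheme of \cite{NNW} applies.

\begin{theorem}[Second regime]\label{thm:up2}
If $\epsilon\le n^{-\gamma}$, Guarantee 2 can be met with $\Oh(M^*)$ measurements. For $p\le1$ the scheme is deterministic.
\end{theorem}

\begin{theorem}[Fast queries]\label{thm:fast}
Let $p=1$ and $L\Delta\le\epsilon^{-2}$. In the strict turnstile model, Guarantee 1 can be met with $\Oh(M)$ real counters, amortized update time $\poly(\Delta)$ and query time $\epsilon^{-1}\poly(\Delta)$, given free access to the random choices.
\end{theorem}

\subsection{Lower Bounds}

\begin{theorem}[Main lower bound]\label{thm:low}
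Let $1/n\le\epsilon\le10^{-6}$ and $\bar M=\min\{M,M^*,n^{1-\gamma}\}$. Every scheme that meets Guarantee 1 or Guarantee $2'$ on non-negative vectors uses $\Omega(\bar M)$ measurements. Every turnstile algorithm that does so uses $\Omega(\bar M\log n)$ bits.
\end{theorem}

\subsection{Consequences}

After scaling, the matrices in Theorems \ref{thm:up1} and \ref{thm:up2} have entries in $\{0,\pm1\}$. Their counters can be kept modulo $\poly(n)$, in $\Oh(\log n)$ bits each. The theorems therefore combine as follows.

\begin{corollary}[Tight bounds]
Let $1/n\le\epsilon\le10^{-6}$ and $m=\min\{M,M^*\}\le n^{1-\gamma}$. Suppose that $M\le M^*$ or $\epsilon\le n^{-\gamma}$. Then Guarantees 2 and $2'$ take $\Theta(m)$ measurements and $\Theta(m\log n)$ bits, whether or not the input vector is promised to be non-negative.
\end{corollary}

\begin{corollary}[Gelfand widths]\label{cor:width}
For $0<p\le1$, $n^\gamma\le m\le n^{1-\gamma}$ and large $n$,
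\[
\inf_{\Phi\in\R^{m\times n}}\ \sup_{0\ne x\in\ker\Phi}\frac{\|x\|_\infty}{\|x\|_p}
=\Theta\left(\frac1{\sqrt m}\Big(\frac{\log n}{m}\Big)^{1/p-1}\right).
\]
\end{corollary}

The case $p=1$ of Corollary~\ref{cor:width} is classical. The proof is in Appendix~\ref{app:width}.

\section{Low-Risk Algorithms}

We use the standard inequality
\begin{equation}\label{eq:tail}
\|z_{-s}\|_q\le s^{1/q-1/p}\|z\|_p,\qquad p\le q\le\infty .
\end{equation}

\begin{fact}[Sign matrices \cite{BDDW,Candes}]\label{fact:sign}
Let $\Phi\in\R^{m\times n}$ have independent uniform entries $\pm m^{-1/2}$, where $m\ge C(sL+\log(1/\delta))$ for a large constant $C$. Fix $z\in\R^n$. With probability $1-\delta/2$, we have $\frac12\|y\|_2\le\|\Phi y\|_2\le2\|y\|_2$ for $y=z$ and for all $4s$-sparse $y$. Also, there is a fixed sign matrix with $\Oh(sL)$ rows from which $\ell_1$-minimization recovers, for every $x$, a vector $\tilde x$ with $\|x-\tilde x\|_1=\Oh(\|x_{-2s}\|_1)$.
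\end{fact}

\begin{fact}[Reed--Solomon matrices \cite{DeVore}]\label{fact:rs}
For $m\ge n^\gamma$ there is a scaled $0/1$ matrix $E$ with $\Oh(m)$ rows and $n$ unit columns whose pairwise inner products are at most $\alpha=\Oh(m^{-1/2})$.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:up1}]
Let $s=\lceil k(\Delta/L)^{p/2}\rceil\ge\lceil k\rceil$ and $m=\lceil C(sL+\Delta)\rceil$. Store $\Phi x$ and $\Psi x$ for two independent matrices as in Fact~\ref{fact:sign}.

As in \cite{CDD}, let $\tilde x$ minimize $\|\Phi(x-\tilde x)\|_2$ among $2s$-sparse vectors. Put $z=x_{-2s}$. Since $x-z$ is a candidate, $\|\Phi(x-z-\tilde x)\|_2\le2\|\Phi z\|_2$. So with probability $1-\delta/2$, the residual $w=x-\tilde x$ satisfies
\[
\|w\|_2\le9\|z\|_2\le9s^{1/2-1/p}\|x_{-s}\|_p .
\]
Output $\hat x=\tilde x+\Psi^T\Psi w$. Then $\hat x_i-x_i=\sum_r\sum_{j\ne i}\Psi_{ri}\Psi_{rj}w_j$. Given $w$ and the $i$-th column of $\Psi$, this is a sum of independent signs with variance at most $\|w\|_2^2/m$. By Hoeffding's inequality and a union bound, with probability $1-\delta$ overall,
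\[
\|\hat x-x\|_\infty\le\sqrt{\frac{2\log(4n/\delta)}m}\,\|w\|_2
\le\Oh(C^{-1/2})\sqrt{\Delta/L}\;s^{-1/p}\|x_{-s}\|_p
\le k^{-1/p}\|x_{-s}\|_p .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:up2}]
It suffices to meet the guarantee up to a constant factor and then rescale $\epsilon$. We may assume $k\le n$, since otherwise we measure every coordinate. Take $E$ from Fact~\ref{fact:rs} with $\Oh(M^*)$ rows and $\alpha\le c/\sqrt{M^*}$, for a small constant $c$. Put $\tau=k^{-1/p}\|x_{-\lceil k\rceil}\|_p$.

\medskip\noindent\textbf{Case 1: $p\le1$.}
Let $s=\lceil\max\{k,M^*/L\}\rceil$. This is $\Oh(M^*/L)$ because $k=\Omega(L)$. Obtain $\tilde x$ from the fixed matrix of Fact~\ref{fact:sign}, and output $\tilde x+E^TE(x-\tilde x)$ as in \cite{NNW}. By \eqref{eq:tail} and \eqref{eq:star}, the error in each coordinate is at most
\[
\alpha\|x-\tilde x\|_1=\Oh\big(\alpha s^{1-1/p}\|x_{-s}\|_p\big)=\Oh(\tau).
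\]

\noindent\textbf{Case 2: $p>1$.}
If $\Delta<k$, then $\Delta L\le M\le M^*$ and Theorem~\ref{thm:up1} applies. Otherwise $u=\min\{\Delta,n\}\ge k$, and $\alpha\le ck^{-1/p}u^{1/p-1}\le c/k$. Multiply the columns of $E$ by independent signs, and let $G$ be the Gram matrix of the result.

Put $z=x_{-2\lceil k\rceil}$, so that $\|z\|_\infty\le\tau$. In the sum $\sum_{j\ne i}G_{ij}z_j$, the largest $\lceil u\rceil$ coordinates of $z$ contribute $\Oh(\alpha u^{1-1/p}\|z\|_p)$ by H\"older's inequality. If other coordinates exist, then $u=\Delta$. By \eqref{eq:tail} and Hoeffding's inequality they contribute $\Oh(\alpha\sqrt\Delta\,u^{1/2-1/p}\|z\|_p)$ for all $i$, with probability $1-\delta$. Hence $\|Gz\|_\infty\le2\tau$.

Output the $2\lceil k\rceil$-sparse vector $\hat x$ that minimizes $\|G(x-\hat x)\|_\infty$. The vector $y=x-z-\hat x$ is $4\lceil k\rceil$-sparse, so
\[
\tfrac12\|y\|_\infty\le(1-4\lceil k\rceil\alpha)\|y\|_\infty\le\|Gy\|_\infty\le2\|Gz\|_\infty\le4\tau .
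\]
Thus $\|x-\hat x\|_\infty\le9\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fast}]
Let $s=\lceil k\sqrt{\Delta/L}\rceil\ge\Delta$. If $s>n/4$, store $x$. Otherwise use \cite[Theorem 2]{LNW}. With probability $1-\delta/2$, it returns a list $T$ of size $\Oh(s)$ containing every $i$ with $x_i\ge\|x\|_1/s$. It takes space $\Oh(sL+L\Delta)$, amortized update time $\poly(\Delta)$ and query time $s\poly(\Delta)$.

Independently, hash the coordinates at random into $\lfloor s/\Delta\rfloor$ groups. Sketch each group with $d=\lceil C\Delta L\rceil$ rows of standard Gaussians. By Chernoff bounds, with probability $1-\delta/4$, every group has $\Oh(\Delta)$ members of $T$, and its remaining part $z$ has $\|z\|_2^2=\Oh(\Delta\|x\|_1^2/s^2)$.

In each group, estimate the members of $T$ by least squares. If there are $u$ of them, each error is distributed as $\|z\|_2\,N(0,1)/\chi_{d-u+1}$. So with probability $1-\delta/4$, all errors are $\Oh(\|z\|_2\sqrt{\Delta/d})\le\epsilon\|x\|_1/5$. One more counter holds $\|x\|_1$. Report the members of $T$ whose estimate is at least $\frac34\epsilon\|x\|_1$.
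\end{proof}

\section{The Lower Bound}

\subsection{Toolkit}

We write $\KL QP$ for relative entropy, and use its chain rule, convexity and data processing inequality. Data processing gives the following bound.

\begin{fact}\label{fact:event}
For any event $\mathcal E$, we have $Q(\mathcal E)\le(\KL QP+\log2)/\log(1/P(\mathcal E))$.
\end{fact}

Let $\phi(y)=y\log y-y+1\ge0$. If $Q$ has density $f$ with respect to $P$, then $\KL QP=\E_P\phi(f)$.

\begin{fact}\label{fact:phi}
Let $y,y'\ge0$ and $c\ge1$. Then $\phi(y)\ge(\sqrt y-1)^2$. If $|y'-1|\le c|y-1|$, then $\phi(y')\le3c^2\phi(y)$.
\end{fact}
\begin{proof}
The first claim is equivalent to $\log\sqrt y\ge1-1/\sqrt y$. For the second, note that $\phi(1+a)/a^2=\int_0^1\frac{1-z}{1+za}\,dz$ is decreasing in $a$. It equals $1$ at $a=-1$ and exceeds $1/3$ at $a=1$. With $a=y-1$ and $a'=y'-1$, this gives
\[
\phi(1+a')\le3\phi(1+|a'|)\le3\phi(1+c|a|)\le3c^2\phi(1+|a|)\le3c^2\phi(1+a).\qedhere
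\]
\end{proof}

Let $\Sigma$ be a finite set of \emph{slots}. A \emph{word} is an element of $[N]^\Sigma$. A \emph{patch} is a subset $R\subseteq\Sigma$ together with a symbol of $[N]$ for each slot in $R$. The restriction $V|_R$ of a word is a patch. Let $\mu$ be the uniform law on words. Let $\rho_\theta$ be the law of the patch that contains each slot independently with probability $\theta$, with independent uniform symbols.

\begin{lemma}[Repair]\label{lem:repair}
Let $\theta\in(0,1)$, let $\nu,\nu'$ be laws on words, and put $\mathcal D=\KL\nu\mu+\KL{\nu'}\mu$. There is a random triple $(V',R,V)$ with $V'\sim\nu'$, $V\sim\nu$ and $V=V'$ outside $R$, such that:
\begin{itemize}
\item[(a)] both $\E\KL{\law(V|_R\mid V')}{\rho_\theta}$ and $\E\KL{\law(V'|_R\mid V)}{\rho_\theta}$ are at most $25\mathcal D/\theta$;
\item[(b)] $\Pr\{u\in R\mid V'\}\le\theta+\eta_u(V')$ for functions $\eta_u\ge0$ with $\E\sum_{u\in\Sigma}\eta_u(V')^2\le8\mathcal D$.
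\end{itemize}
\end{lemma}

\begin{proof}
Let $\kappa_0$ be the law of the triple obtained by drawing $V'\sim\mu$ and overwriting it with an independent patch from $\rho_\theta$. This law is a product over slots and is symmetric in $V$ and $V'$. By the chain rule, (a) follows if the law $\kappa$ of our triple satisfies $\KL\kappa{\kappa_0}\le25\mathcal D/\theta$.

\medskip\noindent\textbf{One Slot.}
Let $f$ and $g$ be the densities of $\nu'$ and $\nu$ with respect to $\mu$. Put
\[
w=\min\{f,g,1\},\qquad f_1=f-(1-\theta)w,\qquad g_1=g-(1-\theta)w,\qquad q=\E_\mu f_1=\E_\mu g_1\ge\theta .
\]
Give mass $(1-\theta)w(i)/N$ to the outcome $(i,\emptyset,i)$, and mass $f_1(i)g_1(j)/(qN^2)$ to the outcome $(i,\Sigma,j)$. The marginals are $\nu'$ and $\nu$. Since $(1-\theta)(1-\E_\mu w)=q-\theta$, we have
\begin{align*}
\KL\kappa{\kappa_0}
&=(1-\theta)\E_\mu w\log w+\E_\mu f_1\log\frac{f_1}\theta+\E_\mu g_1\log\frac{g_1}\theta-q\log\frac q\theta\\
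&=(1-\theta)\E_\mu\phi(w)+\theta\E_\mu\phi(f_1/\theta)+\theta\E_\mu\phi(g_1/\theta)-\theta\phi(q/\theta).
\end{align*}
Clearly $\phi(w)\le\phi(f)+\phi(g)$. Also,
\[
\Big|\frac{f_1}\theta-1\Big|=\frac{|(f-1)+(1-\theta)(1-w)|}\theta\le\frac2\theta\max\{|f-1|,|g-1|\}.
\]
Fact~\ref{fact:phi} now gives $\phi(f_1/\theta)\le12\theta^{-2}(\phi(f)+\phi(g))$, and the same bound holds for $g_1$. Therefore $\KL\kappa{\kappa_0}\le(1+24/\theta)\mathcal D\le25\mathcal D/\theta$.

Given $V'=i$, the slot lies in $R$ with probability $f_1(i)/f(i)\le\theta+\xi(i)$, where $\xi=1-w/f$. Since $w\le f$ and $w$ equals one of $f,g,1$ at each point,
\[
\E\xi(V')^2\le4\E_\mu(\sqrt f-\sqrt w)^2\le8\E_\mu\big[(\sqrt f-1)^2+(\sqrt g-1)^2\big]\le8\mathcal D .
\]

\noindent\textbf{Many Slots.}
Order the slots. Given the triple on the slots before $u$, apply the one-slot construction to the laws $\nu'(V'_u\mid V'_{<u})$ and $\nu(V_u\mid V_{<u})$. Then $V'\sim\nu'$ and $V\sim\nu$. By the chain rule, the expected one-slot values of $\mathcal D$ sum to $\mathcal D$, and the expected one-slot divergences from $\kappa_0$ sum to $\KL\kappa{\kappa_0}$. This proves (a).

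Let $\xi_u$ be the value of $\xi$ at slot $u$, so that $\E\sum_u\xi_u^2\le8\mathcal D$. Given the triple up to and including slot $u$, the law of $V'_{>u}$ depends only on $V'_{\le u}$. So $\Pr\{u\in R\}\le\theta+\xi_u$ holds conditionally on the earlier slots and on all of $V'$. Take $\eta_u=\E[\xi_u\mid V']$. Jensen's inequality gives (b).
\end{proof}

\subsection{Confusing a linear sketch}

\noindent\textbf{Hard Distribution.}
Let $s,t\ge1$ be integers with $s\le n/2$. Put
\[
N=\lfloor n/s\rfloor,\qquad h=\lceil\log n\rceil,\qquad B=\lceil3\cdot10^{6/p}\rceil .
\]
We use $s$ blocks of $N$ coordinates, with unit vectors $e_{r,j}$ for $r\in[s]$ and $j\in[N]$. A slot is a pair $(r,a)\in[s]\times[h]$, and $a$ is its \emph{level}. A symbol $j$ in slot $(r,a)$ stands for the vector $B^ae_{r,j}$. For a word or patch $W$, let $v(W)$ be the sum of the vectors of its symbols.

The distribution $\mathcal P$ is sampled as follows. Choose a uniform slot $\sigma=(r,\ell)$ and a uniform symbol $J$. On the slot set $\Sigma=([s]\times[\ell])\setminus\{\sigma\}$, choose a word $W\sim\mu$ and patches $Z_1,\dots,Z_{t-1}\sim\rho_{1/t}$, all independently. The input is
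\begin{equation}\label{eq:form}
x=tB^\ell e_{r,J}+v(W)+v(Z_1)+\dots+v(Z_{t-1}).
\end{equation}
Each slot contributes at most $t$ symbols, and each block has an entry of size at least $B^\ell$. So every vector of this form is non-negative and satisfies
\begin{equation}\label{eq:props}
\|x\|_1\le2stB^h,\qquad \|x\|_p^p\ge sB^{\ell p},\qquad x_{r,J}\ge tB^\ell,\qquad x_{r,j}\le2tB^{\ell-1}\ \ (j\ne J).
\end{equation}

\begin{theorem}[Confusion]\label{thm:conf}
Let $A$ be an additive map from $\Z^n$ to an abelian group. Suppose that $A$ takes at most $e^b$ values on the non-negative vectors of $\ell_1$ norm at most $2sB^h$. Put $\lambda=b/(sh)$ and $K=50t(t-1)\lambda$. Then there are jointly distributed vectors $X,X'$ of the form \eqref{eq:form}, with the same slot $\sigma=(r,\ell)$ and with symbols $J,J'$, such that:
\begin{itemize}
\item[(i)] $AX=AX'$ always;
\item[(ii)] $\Pr\{J=J'\}\le(\lambda+\log2)/\log N$;
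\item[(iii)] $\KL{\law(X)}{\mathcal P}\le K$ and $\KL{\law(X')}{\mathcal P}\le K$;
\item[(iv)] $\E\big[B^{-\ell p}\max\{\|X\|_p^p,\|X'\|_p^p\}\big]\le2t^p+76s+4K$.
\end{itemize}
\end{theorem}

\begin{proof}
\textbf{One Collision.}
Let $U$ be a uniform word on $[s]\times[h]$, and let $U^\ell$ be its restriction to level $\ell$. Put $F_\ell=A(v(U^1)+\dots+v(U^\ell))$, with $F_0=0$. By additivity and independence, $H(F_\ell\mid U^\ell)=H(F_{\ell-1})$. Since the symbols of $U^\ell$ are independent,
\[
\sum_{\ell=1}^h\sum_{r=1}^sI(U_{r,\ell};F_\ell)\le\sum_{\ell=1}^hI(U^\ell;F_\ell)=\sum_{\ell=1}^h\big(H(F_\ell)-H(F_{\ell-1})\big)\le b .
\]
So $\lambda_\sigma=I(U_\sigma;F_\ell)$ has mean at most $\lambda$ for a uniform slot $\sigma=(r,\ell)$.

Draw such a $\sigma$. Given $\sigma$, let $(J,W)$ and $(J',W')$ be copies of $(U_\sigma,U|_\Sigma)$ that share the value of $F_\ell$ and are independent given it. Each pair is uniformly distributed, and
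\begin{equation}\label{eq:coll}
A\big(B^\ell e_{r,J}+v(W)\big)=A\big(B^\ell e_{r,J'}+v(W')\big).
\end{equation}
For fixed $\sigma$, data processing gives $I(J';J,W)\le\lambda_\sigma$. In particular $I(J;J')\le\lambda_\sigma$. Independent uniform symbols agree with probability $1/N$, so Fact~\ref{fact:event} and averaging over $\sigma$ give (ii).

Since $W$ is independent of $J$, we also have $I(W;J,J')=I(W;J'\mid J)\le\lambda_\sigma$. The same holds for $W'$. Let $\pi$ be the law of $(W,W')$ given $(\sigma,J,J')$, and let $\nu,\nu'$ be its marginals. Then $\mathcal D=\KL\nu\mu+\KL{\nu'}\mu$ satisfies
\begin{equation}\label{eq:D}
\E\mathcal D\le2\lambda .
\end{equation}

\medskip\noindent\textbf{The Chain.}
Given $(\sigma,J,J')$, draw $W_1\sim\nu$ and generate a Markov chain
\[
W_1\to W_1'\to(R_1,W_2)\to W_2'\to\dots\to(R_{t-1},W_t)\to W_t' .
\]
Here $W_i'$ is drawn given $W_i$ according to $\pi$. The pair $(R_i,W_{i+1})$ is drawn given $W_i'$ according to Lemma~\ref{lem:repair} with $\theta=1/t$. By induction, each $(W_i,W_i')$ has law $\pi$, and each $(W_i',R_i,W_{i+1})$ has the law of the lemma.

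The patch put in at step $i$ is $Z_i=W_{i+1}|_{R_i}$, and the patch taken out is $Z_i'=W_i'|_{R_i}$. Define
\[
X=tB^\ell e_{r,J}+v(W_1)+\sum_{i<t}v(Z_i),\qquad
X'=tB^\ell e_{r,J'}+v(W_t')+\sum_{i<t}v(Z_i').
\]
Since $v(Z_i)-v(Z_i')=v(W_{i+1})-v(W_i')$, we get
\[
X-X'=\sum_{i=1}^t\big(B^\ell e_{r,J}+v(W_i)-B^\ell e_{r,J'}-v(W_i')\big).
\]
By \eqref{eq:coll}, every term lies in the kernel of $A$. This proves (i).

\medskip\noindent\textbf{Bounding the Relative Entropy.}
Compare $(\sigma,J,W_1,Z_1,\dots,Z_{t-1})$ with the tuple that defines $\mathcal P$. The triple $(\sigma,J,W_1)$ has exactly the right law. In the chain rule, $Z_i$ contributes the expected divergence from $\rho_{1/t}$ of its law given the preceding entries.

By convexity, this contribution can only grow if we also condition on $J'$ and on the whole chain up to $W_i'$. Under that conditioning, the law of $Z_i$ depends only on $(\sigma,J,J',W_i')$. So Lemma~\ref{lem:repair}(a) and \eqref{eq:D} bound the contribution by $25t\cdot2\lambda$. Summing over $i<t$ and applying data processing gives the bound for $X$.

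For $X'$, read the chain backwards. The triple $(\sigma,J',W_t')$ has the right law. Given $(\sigma,J,J',W_{i+1})$, the pair $(W_i',R_i)$ is independent of the later part of the chain. The second bound of Lemma~\ref{lem:repair}(a) then applies in the same way. This proves (iii).

\medskip\noindent\textbf{Bounding the Norms.}
A slot $u\in\Sigma$ contributes $c_u=1+\#\{i:u\in R_i\}$ symbols to each of $X$ and $X'$. Write $a(u)$ for its level. We claim that
\begin{equation}\label{eq:norm}
B^{-\ell p}\max\{\|X\|_p^p,\|X'\|_p^p\}\le2t^p+2\sum_{u\in\Sigma}2^{a(u)-\ell}c_u^2 .
\end{equation}
For $p\le1$, this follows from the subadditivity of $\|\cdot\|_p^p$ and from $B^p\ge2$. For $p>1$, put $c_\sigma=t$ and bound the $\ell_p$ norm of each block $r'$ by its $\ell_1$ norm. Then use $(\sum_aB^{a-\ell}c_{r',a})^p\le2\sum_a2^{a-\ell}c_{r',a}^p$, which holds by H\"older's inequality.

Let $q_i$ be the probability that $u\in R_i$, given $(\sigma,J,J')$ and the chain up to $W_i'$. By Lemma~\ref{lem:repair}(b), $\sum_iq_i\le1+y_u$, where $y_u=\sum_{i<t}\eta_u(W_i')$. The difference $c_u-1-\sum_iq_i$ is a sum of martingale differences, and its second moment is at most $\E\sum_iq_i$. Hence
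\[
\E c_u^2\le2\E(2+y_u)^2+2\E(1+y_u)\le19+5\E y_u^2 ,
\]
where the expectations are conditional on $\sigma$. By Cauchy--Schwarz, Lemma~\ref{lem:repair}(b) and \eqref{eq:D}, we have $\E\sum_uy_u^2\le16(t-1)^2\lambda$. Finally, $\sum_u2^{a(u)-\ell}\le2s$. So the right side of \eqref{eq:norm} has mean at most $2t^p+76s+160(t-1)^2\lambda$. This proves (iv).
\end{proof}

\subsection{Proof of the lower bound}

\begin{proposition}\label{prop}
Let $\epsilon\le10^{-6}$ and $\delta\le2^{-10}$. Let $t\ge1$ be an integer such that $s=\lfloor10^{-5}t^p/\epsilon\rfloor\le2^{-10}n$. Suppose that Guarantee 1 or $2'$ is met on non-negative vectors by a scheme with $m$ measurements, or by a turnstile algorithm with $m\log n$ bits. Then
\[
m=\Omega\left(s\cdot\min\left\{\log\frac ns,\ \frac{\min\{s,\log(1/\delta)\}}{t(t-1)}\right\}\right),
\]
where the second term is omitted if $t=1$.
\end{proposition}

\begin{proof}
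Note that $t^p\le s$ and $\epsilon s\ge5\cdot10^{-6}t^p$. By \eqref{eq:props}, the entries of all vectors drawn from $\mathcal P$ are at most $n^{\Oh(1)}$.

\medskip\noindent\textbf{Fixing the Sketch.}
Consider first a turnstile algorithm. Lemma~\ref{lem:auto} in Appendix~\ref{app:auto} replaces it by a random additive map into a group of size at most $2^{m\log n}$, with a decoder. Fix all the randomness so that the failure probability under $\mathcal P$ is at most $\delta$, and call the map $A$. Take $X,X'$ from Theorem~\ref{thm:conf}, and set $Y=X$ and $Y'=X'$.

For real measurements we round the matrix, as in \cite{DIPW}. Let $\zeta=n^{-1/p}$, and add to the input from $\mathcal P$ an independent uniform vector from $[0,\zeta)^n$. Fix $\Phi$ and the decoder so that the failure probability under this distribution is at most $\delta$. We may assume that $\Phi$ has orthonormal rows. Let $A=\lfloor T\Phi\rfloor$ entrywise, where $T=40nstB^h/\zeta=n^{\Oh(1)}$. Take $X,X'$ from Theorem~\ref{thm:conf} for this integer matrix.

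Since $AX=AX'$, the vector $y=\Phi^T\Phi(X-X')$ satisfies
\[
\|y\|_1\le\sqrt n\,\|\Phi(X-X')\|_2\le n\|X-X'\|_1/T\le\zeta/10 .
\]
Draw $z$ uniformly from $[0,\zeta)^n$, and let $z'=z+y$ modulo $\zeta$ in each coordinate. Each of $z,z'$ is uniform and independent of $(X,X')$. Set $Y=X+z$ and $Y'=X'+z'$. With probability at least $0.9$ no coordinate wraps around, and then $\Phi Y=\Phi Y'$.

In both cases $b=\Oh(m\log n)$, so $\lambda=\Oh(m/s)$. Moreover, the laws of $Y$ and $Y'$ are within relative entropy $K$ of the input distribution.

\medskip\noindent\textbf{A Good Outcome.}
Suppose that the proposition fails, with a small enough hidden constant. Then
\[
\lambda\le\tfrac1{10}\log N,\qquad K\le\tfrac1{10}\log(1/\delta),\qquad K\le s .
\]
By Fact~\ref{fact:event}, the decoder fails on $Y$ with probability at most $0.2$, and likewise on $Y'$. By (ii), $J=J'$ has probability at most $0.2$. By (iv) and Markov's inequality, $\max\{\|X\|_p^p,\|X'\|_p^p\}>820sB^{\ell p}$ has probability at most $0.1$. The two sketches differ with probability at most $0.1$. These probabilities sum to $0.8$, so some outcome avoids all five events.

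\medskip\noindent\textbf{The Contradiction.}
In that outcome, one output is correct for both $Y$ and $Y'$. Put $\beta=tB^\ell$ and $i=(r,J)$. The added vectors have $\ell_p$ norm at most $1$, so \eqref{eq:props} gives
\[
Y_i\ge\beta,\qquad Y_i'\le3\beta/B,\qquad
\epsilon\max\{\|Y\|_p^p,\|Y'\|_p^p\}\le2000\,\epsilon sB^{\ell p}\le0.02\,\beta^p .
\]
Under Guarantee $2'$, the estimate of coordinate $i$ is within $0.02^{1/p}\beta\le0.15\beta$ of both $Y_i$ and $Y_i'$. This is impossible, since $Y_i-Y_i'>0.9\beta$.

Under Guarantee 1, the list contains $i$, because $i$ is $\epsilon$-heavy in $Y$. But
\[
(Y_i')^p\le10^{-6}\beta^p<\tfrac\epsilon2sB^{\ell p}\le\tfrac\epsilon2\|Y'\|_p^p ,
\]
so the list must not contain $i$. This is again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:low}]
A constant number of repetitions, combined by medians or by majority votes, lets us assume $\delta\le2^{-10}$. For a real $S\in[k,n]$, apply Proposition~\ref{prop} with $t=\lfloor(S/k)^{1/p}\rfloor$. Then $s=\Theta(S)$ and $s\le10^{-5}n$. Also $s\log(n/s)=\Omega(\min\{SL,n^{1-\gamma}\})$.

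If $\bar M\le2kL$, the choice $S=k$, for which $t=1$, proves the theorem. Otherwise $\Delta>2L$, so $\log(1/\delta)\ge\Delta/2$. The proposition then gives
\begin{equation}\label{eq:opt}
m=\Omega\big(\min\{n^{1-\gamma},\ SL,\ k^{2/p}S^{1-2/p}\Delta,\ k^{2/p}S^{2-2/p}\}\big).
\end{equation}
Let $S_0=\bar M/L\in[k,n]$. At $S=S_0$ the second term equals $\bar M$. The third term is non-increasing in $S$ and equals $M$ at $S=M/L$, so it is at least $M$ at $S_0$. It remains to handle the fourth term.

If $p\le1$, the fourth term is also non-increasing, and by \eqref{eq:star} it is at least $M^*$ at $S_0$. If $p>1$ and $S_0\ge\min\{\Delta,n\}$, it is again at least $M^*$ at $S_0$. In the remaining case, take $S=\min\{\Delta,n\}>S_0$. Then the second term exceeds $\bar M$, the fourth equals $M^*$, and the third is at least the fourth. In every case \eqref{eq:opt} gives $m=\Omega(\bar M)$.
\end{proof}

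\begin{thebibliography}{99}
\bibitem{Alon} N. Alon. Perturbed identity matrices have high rank: proof and applications. \emph{Combin. Probab. Comput.}, 18, 2009.
\bibitem{BDDW} R. Baraniuk, M. Davenport, R. DeVore and M. Wakin. A simple proof of the restricted isometry property for random matrices. \emph{Constr. Approx.}, 28, 2008.
\bibitem{Candes} E. J. Cand\`es. The restricted isometry property and its implications for compressed sensing. \emph{C. R. Math.}, 346, 2008.
\bibitem{CCF} M. Charikar, K. Chen and M. Farach-Colton. Finding frequent items in data streams. In \emph{ICALP}, 2002.
\bibitem{CDD} A. Cohen, W. Dahmen and R. DeVore. Compressed sensing and best $k$-term approximation. \emph{J. Amer. Math. Soc.}, 22, 2009.
\bibitem{CM} G. Cormode and S. Muthukrishnan. An improved data stream summary: the count-min sketch and its applications. \emph{J. Algorithms}, 55, 2005.
\bibitem{DeVore} R. DeVore. Deterministic constructions of compressed sensing matrices. \emph{J. Complexity}, 23, 2007.
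\bibitem{DIPW} K. Do Ba, P. Indyk, E. Price and D. P. Woodruff. Lower bounds for sparse recovery. In \emph{SODA}, 2010.
\bibitem{FPRU} S. Foucart, A. Pajor, H. Rauhut and T. Ullrich. The Gelfand widths of $\ell_p$-balls for $0<p\le1$. \emph{J. Complexity}, 26, 2010.
\bibitem{Ganguly} S. Ganguly. Lower bounds on frequency estimation of data streams. In \emph{CSR}, 2008.
\bibitem{JST} H. Jowhari, M. Sa\u{g}lam and G. Tardos. Tight bounds for $L_p$ samplers, finding duplicates in streams, and related problems. In \emph{PODS}, 2011.
\bibitem{Kamath} S. Kamath. Reverse hypercontractivity using information measures. In \emph{Allerton}, 2015.
\bibitem{LNW} Y. Li, V. Nakos and D. P. Woodruff. On low-risk heavy hitters and sparse recovery schemes. In \emph{APPROX/RANDOM}, 2018.
\bibitem{LNgW} Y. Li, H. L. Nguyen and D. P. Woodruff. Turnstile streaming algorithms might as well be linear sketches. In \emph{STOC}, 2014.
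\bibitem{Marton} K. Marton. A measure concentration inequality for contracting Markov chains. \emph{Geom. Funct. Anal.}, 6, 1996.
\bibitem{MOS} E. Mossel, K. Oleszkiewicz and A. Sen. On reverse hypercontractivity. \emph{Geom. Funct. Anal.}, 23, 2013.
\bibitem{NNW} J. Nelson, H. L. Nguyen and D. P. Woodruff. On deterministic sketching and streaming for sparse recovery and norm estimation. \emph{Linear Algebra Appl.}, 441, 2014.
\bibitem{Vybiral} J. Vyb\'iral. Widths of embeddings in function spaces. \emph{J. Complexity}, 24, 2008.
\bibitem{ZZ} C.-H. Zhang and S. S. Zhang. Confidence intervals for low dimensional parameters in high dimensional linear models. \emph{J. R. Stat. Soc. B}, 76, 2014.
\end{thebibliography}

\appendix

\section{From Turnstile Algorithms to Additive Maps}\label{app:auto}

This reduction is due to Ganguly \cite{Ganguly} and to Li, Nguyen and Woodruff \cite{LNgW}. We include a proof to show that nothing is lost in $\delta$.

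\begin{lemma}\label{lem:auto}
A turnstile algorithm with $b$ bits and failure probability $\delta$ yields a random additive map from $\Z^n$ to a group of size at most $2^b$, and a randomized decoder, with failure probability at most $\delta$ on each admissible input.
\end{lemma}
\begin{proof}
Fix the random string. Call a stream \emph{null} if its updates sum to zero. Fix a distribution that gives positive mass to every null stream, including the empty one. Reading a random null stream defines an aperiodic Markov chain on the states. Its recurrent classes are closed under all null streams.

Let $\mathcal C$ be a recurrent class and $x\in\Z^n$. Some recurrent class can be reached from $\mathcal C$ by a stream with sum $x$. Suppose that both $\mathcal C'$ and $\mathcal C''$ can. From the state reached in $\mathcal C'$, a stream with sum $-x$ leads back into $\mathcal C$. A null stream then leads to the start of the route to $\mathcal C''$. So a null stream leads from $\mathcal C'$ to $\mathcal C''$, and the two classes are equal. Call this class $\mathcal C+x$.

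This defines an action of $\Z^n$ on the recurrent classes. Hence $\mathcal C+x$ is determined by the image of $x$ in the quotient of $\Z^n$ by the stabilizer of $\mathcal C$. That quotient has at most $2^b$ elements.

Now feed the algorithm $T$ random null streams, a fixed stream with sum $x$, and $T$ more random null streams. As $T\to\infty$, the final state converges in law to a stationary sample from $\mathcal C+x$, where the law of the class $\mathcal C$ does not depend on $x$. The failure probability is at most $\delta$ for every $T$, and hence also in the limit. The random string and $\mathcal C$ determine the map. The decoder draws the stationary sample and returns the output of that state.
\end{proof}

\section{Gelfand Widths}\label{app:width}

\begin{proof}[Proof of Corollary~\ref{cor:width}]
A deterministic scheme for Guarantee $2'$ outputs $0$ on the whole kernel. So the width is at most $\epsilon^{1/p}$ if such a scheme with $m$ measurements exists. Conversely, if $\|x\|_\infty\le w\|x\|_p$ on $\ker\Phi$, then $\ell_p$-minimization meets Guarantee $2'$ with $\epsilon=2w^p$.

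Let $C$ be a large constant. Choose $\epsilon$ first so that $M^*=m/C$, and then so that $M^*=Cm$. For large $n$, both choices satisfy $1/n\le\epsilon\le n^{-\gamma/4}$ and $M^*\le n^{1-\gamma/4}$. Apply Theorems \ref{thm:up2} and \ref{thm:low} with $\gamma/4$ and $\delta=0$. They show that $m$ measurements suffice for the first choice and do not suffice for the second. For both choices, \eqref{eq:star} gives $\epsilon^{1/p}=\Theta(m^{-1/2}(L/m)^{1/p-1})$.
\end{proof}

\end{document}
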